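\documentclass[12pt,a4paper]{article}
\usepackage[left=25mm,right=25mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{mathpazo}
\usepackage{microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Hyp}{{\mathbb H}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Orb}{{\mathcal O}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\pitop}{N_X^{\mathrm{top}}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\li}{\operatorname{li}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\noindent{\Large \bfseries The second term in the topological Huber theorem}

\vspace{0.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
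\end{center}
\noindent{\bf Abstract.}
Let $X$ be an orientable hyperbolic surface of finite area, other than the thrice-punctured sphere. We show that its primitive closed geodesics of length at most $L$ fall into
\[
\frac{\li(e^L)}{2\,|\Isom(X)|}-\bigl(C_X+o(1)\bigr)\frac{e^{\theta_X L}}{L^{3/2}}
\]
topological types, where $C_X>0$ and $3/4<\theta_X<1$. The exponent $\theta_X$ is the largest correlation number between $X$ and another point of its mapping class group orbit. This gives the asymptotics of the error in a theorem of Basmajian and Parlier, and extends that theorem to surfaces with cusps.

\section{Introduction}

Huber's theorem \cite{Huber} says that a closed hyperbolic surface $X$ has about $e^L/(2L)$ primitive unoriented closed geodesics of length at most $L$. By work of Mirzakhani \cite{Mirzakhani2008,MirzakhaniOrbits}, any one topological type accounts for only polynomially many of them. Let $\pitop(L)$ be the number of types that occur. Aougab and Souto \cite{AougabSouto} bounded it from below by $e^L$ divided by a polynomial, and Basmajian and Parlier \cite{BP} recently proved that, for $X$ closed and orientable,
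\[
\pitop(L)\sim \frac{1}{|\Isom(X)|}\,\frac{e^L}{2L}.
\]
Their proof gives no rate of convergence.

We find the next term, and we allow cusps. Write $\li(x)=\int_2^x dt/\log t$. For distinct points $X,Y$ of Teichm\"uller space, the \emph{correlation number} $M(X,Y)$ of Schwartz and Sharp \cite{SchwartzSharp} is the exponential growth rate of the number of closed geodesics of length close to $L$ on both $X$ and $Y$.

\begin{theorem}\label{thm:main}
Let $X$ be a complete orientable hyperbolic surface of finite area which is not the thrice-punctured sphere. There are constants $C_X>0$ and $\theta_X\in(3/4,1)$ such that, as $L\to\infty$,
\[
\pitop(L)=\frac{\li(e^L)}{2\,|\Isom(X)|}-\bigl(C_X+o(1)\bigr)\frac{e^{\theta_X L}}{L^{3/2}}.
\]
The exponent $\theta_X$ is the maximum of $M(X,\phi X)$ over all mapping classes $\phi$ with $\phi X\neq X$. The maximum is attained by finitely many $\phi$, and these determine $C_X$ through formula \eqref{eq:constant}.
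\end{theorem}

So the asymptotic of \cite{BP}, written with the logarithmic integral, holds with a power saving, and $\theta_X$ is the optimal exponent. In the classical prime geodesic theorem the secondary terms come from the small eigenvalues of the Laplacian. It is part of Theorem~\ref{thm:main} that, on every surface, these terms and the classical error $O(e^{3L/4})$ are of smaller order than the loss due to non-isometric mapping classes. The thrice-punctured sphere has no such mapping classes and is treated in Remark~\ref{rem:variants}.

Basmajian and Parlier work near the Liouville current, where the properness of the mapping class group action on filling currents \cite{ErlandssonMondello} leaves only the isometries. The second term comes from the geodesics that their argument discards. We sort these by the points of the orbit of $X$ on which they have length at most $L$. Each single point is handled by a local limit theorem, due to Lalley \cite{Lalley} and Schwartz--Sharp \cite{SchwartzSharp} for closed surfaces (see also \cite{BabillotLedrappier}), and to Kao, in the recent preprint \cite{Kao}, when there are cusps. The difficulty is that the orbit is infinite. We show that its distant points, taken together, contribute less than a single well chosen Dehn twist.

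Two other works are related to this last step. Basmajian and Parlier \cite{BPentropy} studied the entropies of subsurfaces and showed that non-filling geodesics on a closed surface are exponentially rare. Glorieux \cite{Glorieux} studied the joint growth of two length spectra along sequences in Teichm\"uller space, including those given by iterating a mapping class.

\section{Counting topological types to second order}

Throughout, $X$ is as in Theorem~\ref{thm:main}, $\Sigma$ is the underlying surface and $\chi$ is its Euler characteristic. A \emph{curve} is the free homotopy class of a primitive unoriented closed geodesic. Let $\T$ be the Teichm\"uller space of complete finite area hyperbolic metrics on $\Sigma$. A point $Y\in\T$ is determined by the function $\ell_Y$ which gives the lengths of curves, and $\G_Y(L)$ is the set of curves with $\ell_Y\leq L$. For a finite set $A\subset\T$ put
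\[
N_A(L)=\#\bigcap_{Y\in A}\G_Y(L),
\]
abbreviated to $N_X$, $N_{X,Y}$ and so on.

The group $\Mod(\Sigma)$ consists of all self-homeomorphisms of $\Sigma$ up to isotopy, and a topological type is the $\Mod(\Sigma)$-orbit of a curve. The group acts on $\T$, with $\ell_{\phi Y}(\phi\gamma)=\ell_Y(\gamma)$. The stabilizer of $X$ is the finite group $G_X=\Isom(X)$, and we write $\Orb$ for the orbit of $X$.

For a simple closed geodesic $\alpha$ on $X$, let $h_\alpha$ be the largest critical exponent of the fundamental group of a component of $X\setminus\alpha$. The prime geodesic theorem for geometrically finite surfaces \cite[Chapter~5]{Roblin} gives
\begin{equation}\label{eq:subsurface}
\#\{\gamma\in\G_X(L): i(\gamma,\alpha)=0\}\asymp \frac{e^{h_\alpha L}}{L}.
\end{equation}
As in \cite{BPentropy}, we write $h_*=\sup_\alpha h_\alpha$.

Let $\lambda$ be a compactly supported measured lamination, seen as a measure on the geodesics of the universal cover. For $v\in T^1X$, lift the open geodesic segment of length $1$ with initial vector $v$, and let $I_\lambda(v)$ be the $\lambda$-mass of the geodesics which cross the lift transversally. Transversal crossing is an open condition, so $I_\lambda(v)$ is lower semicontinuous in the pair $(\lambda,v)$. By Fubini's theorem, for either orientation of a closed geodesic $\gamma$,
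\begin{equation}\label{eq:fubini}
\int_\gamma I_\lambda=i(\gamma,\lambda).
\end{equation}

\subsection{Four ingredients}

The first ingredient concerns curves which are short on several surfaces at once. A \emph{length function} is a non-zero finite sum $\ell=\sum c_j\ell_{Y_j}$ with $c_j\geq0$ and $Y_j\in\T$. Its entropy is
\[
h(\ell)=\limsup_{L\to\infty}\frac1L\log\#\{\gamma:\ell(\gamma)\leq L\},
\]
so that $h(\ell_Y)=1$ for all $Y\in\T$. The following statements are known.

\begin{lemma}\label{lem:known}
Let $Y\in\T$ be different from $X$.
\begin{enumerate}[(i)]
\item If $\ell\neq\ell'$ are length functions of entropy $1$, then $h((1-t)\ell+t\ell')<1$ for $0<t<1$.
\item The Manhattan curve $\{(a,b)\in\R_{\geq0}^2: h(a\ell_X+b\ell_Y)=1\}$ is the graph $a=q(b)$ of a real analytic function $q$ on $[0,1]$, with $q(0)=1$, $q(1)=0$ and $q''>0$.
\item For $m$ near $1$, let $H(m)$ be the minimum of $b\mapsto q(b)+mb$, attained at $b_m$, and let $a_m=q(b_m)$. If $R\subset\R^2$ is a product of two bounded intervals of positive length, then as $t\to\infty$
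\[
\#\{\gamma:(\ell_X(\gamma),\ell_Y(\gamma))\in(t,mt)+R\}\sim
\frac{e^{H(m)t}}{2\sqrt{2\pi q''(b_m)}\;t^{3/2}}\int_R e^{a_mx+b_my}\,dx\,dy,
\]
uniformly for $m$ in a neighborhood of $1$.
\end{enumerate}
\end{lemma}

The Manhattan curve was introduced by Burger \cite{Burger}. Parts (i) and (ii) express the analyticity and strict convexity of pressure. See \cite{Sharp} and \cite[Chapter~4]{ParryPollicott} for closed surfaces, and \cite[Theorems~C and~D]{BCKM} and \cite[Section~2]{Kao} for cusped ones. For closed surfaces, (iii) is Lalley's theorem \cite{Lalley,BabillotLedrappier}, whose independence hypothesis is verified in \cite{SchwartzSharp}. For cusped surfaces it is \cite[Theorems~A and~A*]{Kao}. We have divided by $2$ because our curves are unoriented.

We write $a_Y,b_Y$ for the values of $a_m,b_m$ at $m=1$, and $q_Y$ for $q$. By (ii), $a_Y$ and $b_Y$ are positive, and the correlation number is
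\[
M(X,Y)=H(1)=a_Y+b_Y<1 .
\]

\begin{lemma}\label{lem:pairs}
Let $X,Y,Y'$ be distinct points of $\T$.
\begin{enumerate}[(i)]
\item As $L\to\infty$,
\[
N_{X,Y}(L)\sim c_Y\,\frac{e^{M(X,Y)L}}{L^{3/2}},\qquad\text{where}\quad c_Y=\frac{1}{2a_Yb_Y\sqrt{2\pi q_Y''(b_Y)}}.
\]
\item $N_{X,Y,Y'}(L)=O(e^{sL})$ for some $s<\max\{M(X,Y),M(X,Y')\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a=a_Y$, $b=b_Y$ and $M=a+b$.

(i) Fix an integer $k\geq1$. By Lemma~\ref{lem:known}(iii), the number of curves with both lengths in $[L-k,L]$ is asymptotic to
\[
(1-e^{-ak})(1-e^{-bk})\,c_Y\,e^{ML}L^{-3/2}.
\]
Fix a small $\eps>0$, independent of $k$. If both lengths are at most $L$ and one is at most $(1-\eps)L$, then $a\ell_X+b\ell_Y\leq(M-\eps\min\{a,b\})L$. Since $h(a\ell_X+b\ell_Y)=1$, there are $o(e^{ML}L^{-3/2})$ such curves.

For any other curve counted by $N_{X,Y}(L)$, the pair of lengths lies in a square $(L-i,L-j)+[-1,0]^2$, with integers $0\leq i,j\leq\eps L$ and $\max\{i,j\}\geq k$. Apply Lemma~\ref{lem:known}(iii) with $t=L-i$ and $mt=L-j$. As $H(m)\leq a+mb$, this square accounts for $O(e^{ML-ai-bj}L^{-3/2})$ curves, uniformly in $i$ and $j$. The sum over all squares is $O(e^{-k\min\{a,b\}}e^{ML}L^{-3/2})$, with a constant independent of $k$. Now let $k\to\infty$.

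(ii) By (i) we may assume $M(X,Y')=M$. Write $a'=a_{Y'}$ and $b'=b_{Y'}$, with $b'\leq b$ say. The length functions $\ell=a\ell_X+b\ell_Y$ and $\ell'=a'\ell_X+b'\ell_{Y'}$ have entropy $1$. If they were equal, then $a+b=a'+b'$ would give
\[
\ell_Y=\Bigl(1-\frac{b'}{b}\Bigr)\ell_X+\frac{b'}{b}\,\ell_{Y'}.
\]
This contradicts $Y\neq Y'$ when $b'=b$, and Lemma~\ref{lem:known}(i) when $b'<b$. So $\ell\neq\ell'$, and $(\ell+\ell')/2$ has entropy less than $1$. This function is at most $ML$ on every curve counted by $N_{X,Y,Y'}(L)$, which proves (ii).
\end{proof}

From now on we set
\[
\theta=\sup\{M(X,Y):Y\in\Orb,\ Y\neq X\}.
\]
The second ingredient is a pair of lemmas which compare $\theta$ with the other exponents in the problem.

\begin{lemma}\label{lem:lower}
For every simple closed geodesic $\alpha$ on $X$,
\[
\theta>h_\alpha\qquad\text{and}\qquad
\frac1\theta\leq1+\frac{\ell_X(\alpha)^2}{2\pi^2|\chi|}.
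\]
Moreover
\[
\frac1\theta\leq1+\frac{2\log^2(3|\chi|)}{\pi^2|\chi|}<\frac43 .
\]
\end{lemma}

\begin{proof}
Let $Y\neq X$ be the image of $X$ under the Dehn twist about $\alpha$. Curves disjoint from $\alpha$ have the same length on $X$ and $Y$. By \eqref{eq:subsurface} and Lemma~\ref{lem:pairs}(i),
\[
e^{h_\alpha L}L^{-1}=O\bigl(e^{M(X,Y)L}L^{-3/2}\bigr),
\]
and this forces $M(X,Y)>h_\alpha$.

Next, set $\tau_\alpha=1/2$ if $\alpha$ bounds a disk with two cusps, and $\tau_\alpha=1$ otherwise. Put $t=\tau_\alpha\ell_X(\alpha)/2$, and let $Z$ and $Y$ now be obtained from $X$ by Fenchel--Nielsen twists of lengths $t$ and $2t$ along $\alpha$. Then $Y\neq X$ and $Y\in\Orb$. When $\tau_\alpha=1/2$, this is because a pair of pants with two cusps has an isometry which turns its boundary halfway around. Inserting an arc of $\alpha$ at each crossing shows that every curve satisfies
\[
\max\{\ell_X(\gamma),\ell_Y(\gamma)\}\leq\ell_Z(\gamma)+t\,i(\gamma,\alpha).
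\]
On $T^1Z$ the function $I_\alpha$ is bounded, compactly supported and almost everywhere continuous. By Santal\'o's formula, its mean for the Liouville measure is
\[
\kappa=\frac{4\,\ell_X(\alpha)}{2\pi\operatorname{area}(Z)}=\frac{\ell_X(\alpha)}{\pi^2|\chi|}.
\]
Closed geodesics equidistribute towards this measure \cite[Chapter~5]{Roblin}, so by \eqref{eq:fubini} the average of $i(\gamma,\alpha)/\ell_Z(\gamma)$ over $\G_Z(T)$ tends to $\kappa$. Given $\kappa'>\kappa$, Markov's inequality shows that a definite proportion of $\G_Z(T)$ satisfies $i(\gamma,\alpha)\leq\kappa'T$. Hence $N_{X,Y}((1+t\kappa')T)$ is at least a positive constant times $e^T/T$ for large $T$. Letting $\kappa'\to\kappa$, we obtain
\begin{equation}\label{eq:twist}
\frac1\theta\leq\frac1{M(X,Y)}\leq1+t\kappa=1+\frac{\tau_\alpha\,\ell_X(\alpha)^2}{2\pi^2|\chi|}.
\end{equation}

For the last assertion we look for $\alpha$ with
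\begin{equation}\label{eq:short}
\tau_\alpha\,\ell_X(\alpha)^2\leq4\log^2(3|\chi|).
\end{equation}
If $X$ is closed, take a systole, of length $l$. An open disk of radius $l/2$ embeds in $X$, so comparing areas gives $e^{l/2}\leq2\cosh(l/2)\leq2|\chi|+2\leq3|\chi|$, as required.

If $X$ has a cusp, we use a maximal cusp argument as in \cite{Adams}. Enlarge a horoball neighborhood of the cusp until it touches itself at a point $x$. Its area $w$ equals the length of its boundary. Horoball packings of the plane have density at most $3/\pi$ \cite{Boroczky}, so $w\leq6|\chi|$. The geodesic through $x$ orthogonal to the horocycle is a simple arc from the cusp to itself. A regular neighborhood of the arc and the cusp is a pair of pants. Its two other boundary curves are homotopic to simple closed geodesics or to cusps, of lengths $l_1\geq l_2\geq0$. They are also homotopic to the two loops into which $x$ cuts the horocycle.

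Lift the horoball to $\{\operatorname{Im}z>1\}$. Each of the two loops is then represented by a matrix $g\in\mathrm{SL}_2(\R)$ with lower left entry $1$, and has length $|g(\infty)-g^{-1}(\infty)|=|\operatorname{tr}g|$. Therefore
\[
2\cosh(l_1/2)+2\cosh(l_2/2)=w\leq6|\chi|.
\]
We have $l_1>0$, since $X$ is not the thrice-punctured sphere. If $l_2>0$, then $e^{l_2/2}\leq3|\chi|$ and the second curve satisfies \eqref{eq:short}. If $l_2=0$, the first curve bounds a disk with two cusps and $|\chi|\geq2$. Then $e^{l_1/2}\leq6|\chi|\leq(3|\chi|)^{\sqrt2}$, so the first curve satisfies \eqref{eq:short}.

It remains to insert \eqref{eq:short} in \eqref{eq:twist} and to note that, since $(\log^2y)/y\leq4/e^2$ for $y\geq1$,
\[
\frac{2\log^2(3|\chi|)}{\pi^2|\chi|}\leq\frac{24}{\pi^2e^2}<\frac13. \qedhere
\]
\end{proof}

The next proof uses the topology of nodal domains, in the spirit of Otal \cite{Otal}.

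\begin{lemma}\label{lem:eigen}
If $s(1-s)$ is an $L^2$-eigenvalue of the Laplacian of $X$ with $1/2<s<1$, then $s\leq h_*$.
\end{lemma}

\begin{proof}
A real eigenfunction has mean zero, and its positive and negative parts both have Rayleigh quotient $s(1-s)$. Let $1/2<s'<s$. By approximating these two parts with compactly supported functions, we find disjoint compact connected smooth subsurfaces $\Omega_+$ and $\Omega_-$ whose first Dirichlet eigenvalues are less than $s'(1-s')$.

Let $\Gamma_\pm$ be the image of $\pi_1(\Omega_\pm)$ in $\pi_1(X)$. As $\Omega_\pm$ lifts to $\Hyp/\Gamma_\pm$, the bottom of the spectrum of this cover is less than $s'(1-s')$. For a group of critical exponent $\delta$, the bottom of the spectrum is $\delta(1-\delta)$ if $\delta\geq1/2$, and $1/4$ otherwise \cite{Sullivan}. So both $\Gamma_\pm$ have critical exponent greater than $s'$. In particular neither $\Omega_\pm$ lies in a disk or a once-punctured disk.

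If every boundary component of $\Omega_+$ bounded a disk or a once-punctured disk, these disks would be the components of $X\setminus\Omega_+$, and one would contain $\Omega_-$. So some boundary component of $\Omega_+$ is isotopic to a simple closed geodesic $\alpha$. Then $\Gamma_+$ is conjugate into the fundamental group of a component of $X\setminus\alpha$, and $s'<h_\alpha\leq h_*$. Let $s'\to s$.
\end{proof}

The third ingredient controls all distant points of the orbit at once. It can be seen as a quantitative substitute for the properness used in \cite{BP}.

\begin{lemma}\label{lem:far}
Let $\sigma>1/2$ satisfy $\sigma>h_\alpha$ for every simple closed geodesic $\alpha$. Then there are $s<\sigma$ and a finite set $F\subset\Orb$ such that
\[
\#\{\gamma\in\G_X(L):\ell_Y(\gamma)\leq L\text{ for some }Y\in\Orb\setminus F\}=O(e^{sL}).
\]
\end{lemma}

The proof follows the usual pattern of large deviation bounds for periodic orbits \cite{Kifer}, and needs two facts about the geodesic flow. Below, $\mu$ and $\mu_k$ are invariant probability measures on $T^1X$, and $h(\mu)\leq1$ is the entropy of $\mu$.
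\begin{enumerate}[(a)]
\item For $f$ smooth and compactly supported, let $P(f)=\sup_\mu\bigl(h(\mu)+\int f\,d\mu\bigr)$. If $s>\max\{P(f),0\}$, then $\sum_{\gamma\in\G_X(L)}\exp\int_\gamma f=O(e^{sL})$, however the geodesics are oriented. This is \cite[Theorems~4.7 and~6.1]{PPS}, because all closed geodesics meet a fixed compact set.
\item If $\mu_k$ converges vaguely to $c\mu$ with $0\leq c\leq1$, then $\limsup h(\mu_k)\leq c\,h(\mu)+(1-c)/2$. For cusped $X$ this is the main theorem of \cite{EKP}. For closed $X$ we have $c=1$, and it is the upper semicontinuity of entropy \cite{Bowen}.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
Let $\ML_1$ be the compact space of compactly supported measured laminations of length $1$ on $X$. In the first three steps we fix $\lambda\in\ML_1$ and the open set $U=\{I_\lambda>0\}\subset T^1X$.

\smallskip
\emph{Step 1. There is $\beta\in[1/2,\sigma)$ such that $h(\mu)\leq\beta$ whenever $\mu(U)=0$.}

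Choose a minimal component $\lambda_0$ of $\lambda$. If it is a closed geodesic, call it $\alpha$. Otherwise let $S$ be the subsurface with geodesic boundary which it fills, and let $\alpha$ be a boundary geodesic of $S$, or any simple closed geodesic if $S$ has no boundary. Set $\beta=\max\{h_\alpha,1/2\}$.

We may assume that $\mu$ is ergodic. Almost every geodesic is recurrent in both directions and does not cross $\lambda_0$. When $\lambda_0$ is not closed, its complementary regions in the interior of $S$ are ideal polygons, once-punctured ideal polygons and crowns \cite{CEG}. A geodesic which meets one of these regions without crossing $\lambda_0$ has an end which goes out a cusp, or is asymptotic to $\lambda_0$ or to $\partial S$. It is therefore not recurrent in both directions.

So in all cases either $\mu$ is carried by the leaves of $\lambda_0$, or it is carried by $\alpha$, or it is carried by the geodesics which stay in one component of $X\setminus\alpha$. In the first two cases $h(\mu)=0$, because simple geodesics have polynomial complexity \cite{BirmanSeries}. In the third, $\mu$ lifts to the cover associated with that component, and the variational principle \cite[Theorem~6.1]{PPS} gives $h(\mu)\leq h_\alpha$.

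\smallskip
\emph{Step 2. There is a smooth $f\geq0$ with compact support in $U$ such that $P(-f)<\sigma$.}

Take smooth functions $0\leq f_1\leq f_2\leq\cdots$ with compact supports in $U$, tending to $+\infty$ at every point of $U$. Suppose $P(-f_k)\geq\sigma$ for all $k$, and fix $\beta'\in(\beta,\sigma)$. There are measures $\mu_k$ with
\[
h(\mu_k)-\int f_k\,d\mu_k\geq\beta'.
\]
Thus $h(\mu_k)\geq\beta'$, and $\int f_j\,d\mu_k\leq1$ for $j\leq k$. Pass to a subsequence with vague limit $c\mu$. Then $c\int f_j\,d\mu\leq1$ for all $j$, so $c=0$ or $\mu(U)=0$. By (b) and Step 1, $\limsup h(\mu_k)\leq\beta$, a contradiction.

\smallskip
\emph{Step 3. There are a neighborhood $V$ of $\lambda$ in $\ML_1$, $\eps>0$ and $s<\sigma$ such that}
\begin{equation}\label{eq:few}
\#\{\gamma\in\G_X(L):i(\gamma,\lambda')\leq\eps L\text{ for some }\lambda'\in V\}=O(e^{sL}).
\end{equation}

By joint lower semicontinuity and the compactness of the support of $f$, there are $V$ and a constant $C$ such that $f\leq C I_{\lambda'}$ for all $\lambda'\in V$. By \eqref{eq:fubini}, the curves in \eqref{eq:few} satisfy $\int_\gamma f\leq C\eps L$. Choose $s_0$ with $\max\{P(-f),0\}<s_0<\sigma$. By (a), the number of these curves is at most
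\[
e^{C\eps L}\sum_{\gamma\in\G_X(L)}e^{-\int_\gamma f}=O\bigl(e^{(s_0+C\eps)L}\bigr),
\]
and it suffices to take $\eps$ small.

\smallskip
\emph{Step 4. Conclusion.}

Finitely many of the sets $V$ cover $\ML_1$. Hence \eqref{eq:few} holds with $V=\ML_1$, for some $\eps>0$ and $s<\sigma$. Fix simple closed geodesics $\eta_1,\dots,\eta_r$ which together fill $\Sigma$. By the collar lemma there is $D$ with $i(\gamma,\eta_j)\leq D\ell_X(\gamma)$ for all $\gamma$ and $j$. Consequently
\[
i(\gamma,\phi\eta_j)\leq D\,\ell_{\phi X}(\gamma)\qquad\text{for all }\phi\in\Mod(\Sigma).
\]
There are finitely many curves of bounded length, and a filling system has finite stabilizer. So only finitely many $\phi$ satisfy $\ell_X(\phi\eta_j)\leq D/\eps$ for all $j$. Let $F$ consist of the corresponding points $\phi X$. If $\phi X\notin F$ and $\ell_{\phi X}(\gamma)\leq L$, then for some $j$ the lamination $\lambda'=\phi\eta_j/\ell_X(\phi\eta_j)\in\ML_1$ satisfies $i(\gamma,\lambda')\leq\eps L$. The lemma now follows from \eqref{eq:few}.
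\end{proof}

The fourth ingredient bounds the number of symmetric curves. The idea of cutting such a curve in half is taken from \cite[Lemma~2.3]{BP}, which treats isometries of a closed surface. We need to allow cusps, and also symmetries which are not isometries of $X$.

\begin{lemma}\label{lem:sym}
Let $\psi\in\Mod(\Sigma)$ be non-trivial and of finite order. For every $s>1/2$, the number of curves in $\G_X(L)$ fixed by $\psi$ is $O(e^{sL})$.
\end{lemma}

\begin{proof}
We show that the sum of $e^{-s\ell_X(\gamma)}$ over all curves fixed by $\psi$ converges. Realize $\psi$ as an isometry of some $Z=\Hyp/\Gamma$ in $\T$ \cite{Kerckhoff}. The lifts of its powers form a discrete group $\widehat\Gamma$ of isometries of $\Hyp$, containing $\Gamma$ with finite index. In this proof segments, axes and horoballs refer to the metric of $Z$. Choose a $\widehat\Gamma$-invariant family of open horoballs at the parabolic points, with disjoint closures, and call a point \emph{thick} if it lies in none of them. Let $K$ be a compact set of thick points whose $\Gamma$-translates cover all thick points, and fix $o\in K$.

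Represent $X$ by a metric on $\Hyp/\Gamma$ which is bi-Lipschitz to that of $Z$. The images of this metric under the powers of $\psi$ lift to finitely many distance functions on $\Hyp$. Let $d$ be their average. It is $\widehat\Gamma$-invariant, and we write $|u|=d(o,uo)$ for $u\in\widehat\Gamma$. If $E\subset\widehat\Gamma$ is a union of finitely many horoball stabilizers and a finite set, then
\begin{equation}\label{eq:series}
\sum_{u\in\widehat\Gamma}e^{-2s|u|}<\infty\qquad\text{and}\qquad\sum_{u\in E}e^{-s|u|}<\infty.
\end{equation}
Indeed, for each of the averaged metrics $\Gamma$ has critical exponent $1$ and its parabolic subgroups have critical exponent $1/2$. An average is at least the smallest of its terms, and finite extensions do not affect convergence.

By the Morse lemma there is $C$ such that
\begin{equation}\label{eq:morse}
d(x,y)+d(y,z)\leq d(x,z)+C\qquad\text{whenever }y\in[x,z].
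\end{equation}
Let $\gamma$ be fixed by $\psi$ and represented by $g\in\Gamma$, with axis $\Lambda$. For $x\in\Lambda$, \eqref{eq:morse} gives $d(x,g^nx)\geq n(d(x,gx)-C)$. As $\gamma$ has the same length on all the surfaces $\psi^jX$, we also have $d(x,g^nx)/n\to\ell_X(\gamma)$. Therefore
\begin{equation}\label{eq:axis}
d(x,gx)\leq\ell_X(\gamma)+C\qquad\text{for all }x\in\Lambda.
\end{equation}

The stabilizer of $\Lambda$ in $\widehat\Gamma$ strictly contains $\langle g\rangle$. If it contains the reflection in $\Lambda$, then $\gamma$ is a component of the fixed set of a non-trivial power of $\psi$, and there are finitely many such curves. Otherwise it acts faithfully on $\Lambda$, and is infinite cyclic or infinite dihedral.

In the cyclic case $g=u^k$ with $u\in\widehat\Gamma$ and $k\geq2$. The axis contains a thick point $x$, and after conjugating in $\Gamma$ we may assume $x\in K$. By \eqref{eq:morse} and \eqref{eq:axis}, $2|u|\leq\ell_X(\gamma)+O(1)$. Since $u$ determines $\gamma$, the sum over these curves converges by \eqref{eq:series}.

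In the dihedral case $g=\rho'\rho$, where $\rho,\rho'\in\widehat\Gamma$ are involutions reversing $\Lambda$. The segment of $\Lambda$ between their fixed points is a fundamental domain for $\langle\rho,\rho'\rangle$, so it contains a thick point $x$. Again we may assume $x\in K$. As $x$ lies between $\rho x$ and $\rho'x=g\rho x$, we get $|\rho|+|\rho'|\leq\ell_X(\gamma)+O(1)$. It is thus enough to show that the sum of $e^{-s|\rho|}$ over all involutions $\rho\in\widehat\Gamma$ converges.

An involution $\rho$ fixes the midpoint $y$ of $[o,\rho o]$. Let $z$ be the last thick point of $[o,y]$, choose $u\in\Gamma$ with $z\in uK$, and put $\rho_0=u^{-1}\rho u$. If $z=y$, then $\rho_0$ fixes a point of $K$. If not, $\rho$ preserves the horoball containing $y$, so $\rho_0$ preserves a horoball whose closure meets $K$. Hence $\rho_0$ belongs to a fixed set $E$ as in \eqref{eq:series}. The points $o,z,\rho z,\rho o$ lie in this order on a segment, so \eqref{eq:morse} gives
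\[
|\rho|\geq2|u|+|\rho_0|-O(1).
\]
The pair $(u,\rho_0)$ determines $\rho$, and \eqref{eq:series} completes the proof.
\end{proof}

\subsection{Proof of the theorem}

By Lemma~\ref{lem:lower}, $\theta>3/4$ and $\theta>h_\alpha$ for all $\alpha$. So Lemma~\ref{lem:far} applies with $\sigma=\theta$. Let $s<\theta$ and $F$ be as it provides. We may enlarge them so that $s>3/4$ and $X\in F$.

For $Y\in\Orb\setminus F$ we have $N_{X,Y}(L)=O(e^{sL})$, and so $M(X,Y)\leq s$. It follows that
\[
\Orb_{\max}=\{Y\in\Orb\setminus\{X\}:M(X,Y)=\theta\}
\]
is a non-empty subset of $F$. In particular $\theta$ is a maximum, attained finitely often, and $\theta<1$.

For any simple closed geodesic $\alpha$, a high power of the Dehn twist about $\alpha$ takes $X$ outside $F$ and preserves the lengths of the curves disjoint from $\alpha$. By \eqref{eq:subsurface}, $h_\alpha\leq s$, and hence $h_*\leq s$. The prime geodesic theorem with error term (\cite[Section~9.6]{Buser}, \cite[Theorem~10.5]{Iwaniec}) states that
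\[
2N_X(L)=\li(e^L)+\sum_{1/2<s_j<1}\li(e^{s_jL})+O(e^{3L/4}),
\]
where the $s_j(1-s_j)$ are the finitely many eigenvalues in $(0,1/4)$. Lemma~\ref{lem:eigen} gives $s_j\leq s$, so
\begin{equation}\label{eq:pgt}
N_X(L)=\tfrac12\li(e^L)+O(e^{sL}).
\end{equation}

We now count types. For $\gamma\in\G_X(L)$, let $m_L(\gamma)$ be the number of curves in $\G_X(L)$ of the same type as $\gamma$. Then
\[
\pitop(L)=\sum_{\gamma\in\G_X(L)}\frac1{m_L(\gamma)}.
\]
Consider the set
\[
\Orb_L(\gamma)=\{Y\in\Orb:\ell_Y(\gamma)\leq L\},
\]
which contains $X$. For all but $O(e^{sL})$ curves it is contained in $F$. The stabilizer of $\gamma$ preserves $\Orb_L(\gamma)$, so in that case it lies in the finite set $\{\phi:\phi X\in F\}$, and its elements have finite order. We apply Lemma~\ref{lem:sym} to each non-trivial element of finite order in this set. The outcome is that all but $O(e^{sL})$ curves of $\G_X(L)$ have trivial stabilizer and satisfy $\Orb_L(\gamma)\subset F$. For such a curve,
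\[
m_L(\gamma)=\#\{\phi:\ell_X(\phi^{-1}\gamma)\leq L\}=\#\{\phi:\phi X\in\Orb_L(\gamma)\}=|G_X|\,|\Orb_L(\gamma)|.
\]
Therefore
\[
\pitop(L)=\frac1{|G_X|}\sum_{\gamma\in\G_X(L)}\frac1{|\Orb_L(\gamma)\cap F|}+O(e^{sL}).
\]
If $B$ is a finite set containing $X$, expanding $\int_0^1(1-x)^{|B|-1}dx$ shows that $1/|B|$ is the sum of $(-1)^{|A|-1}/|A|$ over all $A$ with $X\in A\subset B$. Taking $B=\Orb_L(\gamma)\cap F$ and summing over $\gamma$, we find
\begin{equation}\label{eq:expansion}
\pitop(L)=\frac1{|G_X|}\sum_{X\in A\subset F}\frac{(-1)^{|A|-1}}{|A|}\,N_A(L)+O(e^{sL}).
\end{equation}

This is a finite sum. The term $A=\{X\}$ is given by \eqref{eq:pgt}. By Lemma~\ref{lem:pairs}(i), a pair $\{X,Y\}$ with $Y\in\Orb_{\max}$ has $N_A(L)\sim c_Ye^{\theta L}L^{-3/2}$, and the remaining pairs have growth rate less than $\theta$. By Lemma~\ref{lem:pairs}(ii), so do all sets $A$ with at least three elements. This proves Theorem~\ref{thm:main}, with $\theta_X=\theta$ and
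\begin{equation}\label{eq:constant}
C_X=\frac1{4\,|\Isom(X)|}\sum_{Y\in\Orb_{\max}}\frac{1}{a_Yb_Y\sqrt{2\pi q_Y''(b_Y)}}>0 .
\end{equation}

\subsection{Closing comments}

\begin{remark}\label{rem:variants}
The twists used above preserve orientation. So the theorem and its proof remain valid for types under the orientation preserving mapping class group, once $\Isom(X)$ is replaced by $\Isom^+(X)$ and $\Orb$ by the orbit under that group.

On the thrice-punctured sphere all twelve mapping classes are isometries. There are no simple closed geodesics, so the proof of Lemma~\ref{lem:eigen} shows that there is no eigenvalue in $(0,1/4)$. Lemma~\ref{lem:sym} applies unchanged, and we get $\pitop(L)=\li(e^L)/24+O(e^{3L/4})$. Thus the asymptotic of \cite{BP} holds on every orientable hyperbolic surface of finite area.
\end{remark}

\begin{remark}
No power saving is uniform in $X$. By Lemma~\ref{lem:lower}, $\theta_X\to1$ when the systole tends to $0$, and also when $|\chi|\to\infty$, whatever the spectral gap. Uniformity can fail on compact subsets of moduli space as well. Suppose that $X_k\to X_0$ in $\T$, and that $\psi$ fixes $X_0$ but none of the $X_k$. Then $X_k$ and $\psi X_k$ are $(1+o(1))$-bi-Lipschitz as marked surfaces, so $\theta_{X_k}\geq M(X_k,\psi X_k)\to1$.
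\end{remark}

\begin{remark}
Formula \eqref{eq:expansion} can be pushed beyond the second term. Lemma~\ref{lem:far} applies to any $\sigma>\max\{h_*,1/2\}$, so for a large enough finite set $F$ the formula holds with error $O(e^{\sigma L})$. To that precision, counting types reduces to counting curves which are short on finitely many surfaces at once.
\end{remark}

\end{document}
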